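\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fm}{\mathfrak{m}}
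\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\title{A monodromy theorem for the local A-model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the quantum connection defined by the exceptional curves of a
crepant resolution of a projective variety is the germ of an algebraic
connection with regular singularities. The dimension is arbitrary and no torus
action is assumed. If the curve classes with nonzero two-point invariants span
the exceptional classes, the algebraic connection can be chosen with nilpotent
$p$-curvature and quasi-unipotent local monodromy. The same conclusions hold for
every projective Calabi--Yau manifold whose quantum connection has an algebraic
model at all.
\end{abstract}
\maketitle

\section{Introduction}
This paper establishes the monodromy theorem for the quantum connection of a
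local Calabi--Yau manifold, without using a mirror. The main results are
Theorems \ref{main} and \ref{general}. We first describe them and the contents
of the paper, and then discuss local mirror symmetry and earlier work. Varieties
and cohomology groups are over $\C$ unless another field is mentioned.

\subsection{The monodromy theorem}
A Gauss--Manin connection is algebraic, has regular singularities, and has
quasi-unipotent local monodromy. Mirror symmetry predicts these properties for
the quantum connection of a compact or local Calabi--Yau manifold, after a
change of coordinates and of frame. By definition, however, the quantum
connection is only a formal power series.

Let $f:X\to Y$ be a crepant resolution of a projective Gorenstein variety, and
consider the quantum connection defined by the curves contracted by $f$.
Theorem \ref{main} says that it converges and is the germ of an algebraic
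connection with regular singularities. The Hodge filtration, the pairing and the
Frobenius filtration of Konishi and Minabe \cite{KM} are algebraic as well.
Under a spanning condition on the nonzero invariants, the local monodromy is
quasi-unipotent. Precise statements are in \S\ref{sec:results}.

\subsection{From an algebraic model to a regular one}
An algebraic model of a quantum connection need not be regular. For example, the
mirror map $Q=te^t$ turns the classical connection into an algebraic one, and
any model can be twisted by an exponential function. Nor is there any reason for
a given mirror map to be integral. We therefore work with an object which does
not depend on the model.

In \S\ref{sec:sym} we determine the infinitesimal symmetries of the A-model
period map and show that they form an algebraic Lie algebra. In
\S\ref{sec:can} we use jets of the period map to construct a variety over $\Q$
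with a canonical flat connection, which is the quantum connection modulo these
symmetries. Integrality of Gopakumar--Vafa invariants makes its $p$-curvature
nilpotent, so that Katz's theorem \cite{Ka} applies. In \S\ref{sec:proof} we
lift it to a regular model. This part also applies to compact Calabi--Yau
manifolds (Theorem \ref{general}).

It remains to find one algebraic model when $f$ is birational
(\S\S\ref{sec:shift}--\ref{sec:model}). In this case relatively anti-ample line
bundles have sections $s$. We take the Fourier transform of the equivariant
quantum cohomology of a resolution of the conic bundle $uv=sw$, and show that it
is the solution of a finite system of linear equations.

\subsection{Local mirror symmetry and earlier work}
For toric varieties, the monodromy theorem comes from explicit hypergeometric
mirrors \cite{Gi,CKYZ}; see \cite{RS,Mo} for the $D$-module theory. Konishi and
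Minabe \cite{KM} found mixed Frobenius structures in the local A-model of weak
Fano toric surfaces and of $\PP^3$, and asked for their B-model counterpart.
Shamoto \cite{Sh} constructed it in the toric case. For threefold contractions
of a del Pezzo surface to a point, see \cite{LWW}.

The closest general results concern the canonical bundle of a Fano manifold $S$.
Its quantum connection is a Fourier--Laplace transform of that of $S$
\cite{IMM}, hence algebraic. Regularity then corresponds to the exponential type
conjecture of \cite{KKP}, proved by Pomerleano and Seidel \cite{PS} in the
presence of a smooth anticanonical divisor and by Chen \cite{Ch} in general. The
use of Katz's theorem in quantum cohomology goes back to these works. The
$p$-curvature of the formal quantum connection of a Calabi--Yau threefold is
studied in \cite{BLP}.

Several of our tools are borrowed. The Fourier transform by shift operators is
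due to Iritani \cite{Ir17,Ir23,Ir25}. The use of the Hodge--Riemann relations on
endomorphisms follows \cite{LL}. Passing to jets modulo a group is the classical
construction of the Schwarzian equation; compare \cite{MPT}.

We do not prove that our models are of geometric origin, or that they carry a
polarized real structure. We also do not prove that a compact Calabi--Yau
manifold has an algebraic model.

\section{The quantum connection and its algebraic models}\label{sec:results}
\subsection{The quantum connection}
Let $X$ be a connected smooth projective variety of dimension $n$, and let
$f:X\to Y$ be a morphism onto a projective variety. We call $f$ \emph{crepant}
if $K_X$ is the pullback of a line bundle on $Y$, and we assume this throughout.
The two basic cases are a crepant resolution, and the map from a Calabi--Yau
manifold to a point.

Put $H^k=H^{2k}(X)$ and $H=\bigoplus_kH^k$. We identify a class with the
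operator of cup product by it. Define
\[
F^j=H^{\le n-j},\qquad
\langle\alpha,\alpha'\rangle=(-1)^k\int_X\alpha\cup\alpha'\quad(\alpha\in H^k).
\]
Let $I_0\subset H^1$ be the space of classes of degree zero on all contracted
curves. It contains $c_1(X)$ and the pullback $\ell$ of an ample class of $Y$.
Choose $f$-ample line bundles $\omega_1,\dots,\omega_r$ whose classes form a
basis of $H^1/I_0$.

Let $\beta\in H_2(X,\Z)/\mathrm{torsion}$ be a nonzero class with
$\ell\cdot\beta=0$. Define $A_\beta\in\End(H)$ by requiring
$\int_XA_\beta\alpha\cup\alpha'$ to be the genus zero two-point Gromov--Witten
invariant of $\alpha,\alpha'$ in degree $\beta$. Then
$A_\beta H^k\subset H^{k+1}$ and $A_\beta1=0$. Quantum multiplication by
$a\in H^1$ at $\tau\in H^1$ is
\[
\Omega_\tau(a)=a+\sum_\beta(a\cdot\beta)\,e^{\tau\cdot\beta}A_\beta .
\]
If $\tau\equiv\sum\omega_i\log Q_i$ modulo $I_0$, this is a power series in
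$Q_1,\dots,Q_r$. The \emph{quantum connection} of $f$ is the flat connection
$d+\Omega$ on the trivial bundle with fiber $H$. The pairing and the operators
$\delta\in I_0$ are flat.

We say that the quantum connection \emph{converges} if the series converge for
small $|Q_i|$. We then denote the corresponding convex domain by
$\cU\subset H^1$. There is a unique solution of $dL=L\Omega$ of the form
\begin{equation}\label{L}
L(\tau)=e^\tau\Big(1+\sum_\beta e^{\tau\cdot\beta}L_\beta\Big).
\end{equation}
Here $L_\beta$ is the sum of $A_\beta$ and of operators raising the degree by at
least two.

\subsection{Results}
\begin{definition}
Suppose that the quantum connection converges. An \emph{algebraic model} of it
consists of
\begin{itemize}
\item a connected smooth quasi-projective variety $B$ and an algebraic vector
bundle $E$ on $B$ with a flat algebraic connection,
\item a filtration of $E$ by algebraic subbundles, a flat algebraic pairing, and
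flat algebraic endomorphisms depending linearly on $\delta\in I_0$,
\item a holomorphic submersion $m:B'\to\cU$ from a nonempty analytic open subset
of $B$, called the mirror map, and an isomorphism of the above data over $B'$
with the pullback of $(H,d+\Omega,F,\langle~,~\rangle,I_0)$.
\end{itemize}
\end{definition}
A connection on $B$ is \emph{regular} (resp.\ \emph{quasi-unipotent}) if its
pullback to every smooth curve has regular singularities (resp.\ quasi-unipotent
monodromy) at every puncture. Replacing $B$ by a subvariety, we can always make
$m$ a local biholomorphism. This preserves both properties.

Put
\[
I=\{a\in H^1\mid a\cdot\beta=0\text{ whenever }A_\beta\ne0\}\supset I_0 .
\]
The \emph{spanning condition} is the equality $I=I_0$. It says that the classes
$\beta$ with $A_\beta\ne0$ span the space of contracted curve classes.

\begin{theorem}\label{main}
Let $f$ be crepant and birational.
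\begin{itemize}
\item[(i)] The quantum connection converges and has a regular algebraic model.
\item[(ii)] If the spanning condition holds, it has an algebraic model which is
regular and quasi-unipotent and which, spread out over a finitely generated
ring, has nilpotent $p$-curvature.
\end{itemize}
\end{theorem}

This is the combination of the next two statements, which are proved in
\S\ref{sec:proof} and \S\ref{sec:model} respectively.

\begin{theorem}\label{general}
Let $f$ be crepant. If the quantum connection converges and has an algebraic
model, then it has models as in Theorem \ref{main} (i) and, under the spanning
condition, (ii).
\end{theorem}

\begin{proposition}\label{exist}
If $f$ is crepant and birational, the quantum connection converges and has an
algebraic model.
\end{proposition}

\begin{remark}
If $r=1$, the conclusion of (ii) needs no spanning condition. Indeed, if the
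condition fails then all $A_\beta$ vanish, and $d+d\tau$ on $B=H^1$ is a model
of the required kind.
\end{remark}

\begin{remark}
An algebraic generator of $F^nE$ corresponds to $\varpi\cdot1$ for a holomorphic
function $\varpi$ on $B'$. So Theorem \ref{main} says that the components of the
$I$-function $\varpi\,L(m)1$ satisfy a Fuchsian differential equation along
every algebraic curve in $B$ which meets $B'$.
\end{remark}

\subsection{The Frobenius filtration and examples}
The nilpotent construction of \cite[\S3]{KM}, applied to $\ell$, gives the
ideals $\operatorname{Im}\ell+\operatorname{Ker}\ell^k$ and nondegenerate forms
on their graded quotients. These are built from $\ell$ and the pairing alone.
In a model they therefore extend to flat algebraic subbundles and, with the sign
in $\langle~,~\rangle$, to flat algebraic forms. The subbundles and their
quotients inherit regularity and quasi-unipotence.

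\begin{example}
Let $S$ be a weak Fano manifold of any dimension and let
$X=\PP(\cO_S\oplus K_S)$. The section at infinity $\Delta_0$ is nef and big, and
$-K_X=2\Delta_0$. By the base point free theorem, $\Delta_0$ defines a crepant
birational morphism with $\ell=\Delta_0$. The quotient $H/\ell H=H^{\rm ev}(S)$
carries the local quantum connection of $S$, as in \cite[\S\S8--9]{KM}, and
$E/\ell E$ is a regular algebraic extension of it.
\end{example}

\begin{example}
A projective crepant resolution of a quasi-projective variety with isolated
Gorenstein singularities can be compactified so that $f$ is an isomorphism near
the boundary. Hence Theorem \ref{main} applies to all such resolutions.
\end{example}

\subsection{Integrality}
\begin{lemma}\label{integral}
(i) For an integral class $a\in H^1$, the operators $2(a\cdot\beta)A_\beta$
preserve the integral lattice of $H$.\\
(ii) If $A_\beta\ne0$, then $A_{p\beta}\ne0$ for almost all primes $p$.
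\end{lemma}
\begin{proof}
All $A_\beta$ vanish if $n\le2$, so let $n\ge3$. We use the following theorem of
Ionel and Parker \cite[Theorem 9.2]{IP}. On a closed semipositive symplectic
manifold of real dimension at least six, the genus zero invariants with $j$
integral insertions, in classes with $c_1\cdot\beta=0$, have the form
$\sum_{\beta=k\beta'}k^{j-3}n_{\beta'}$ with $n_{\beta'}\in\Z$. Algebraic and
symplectic invariants agree by \cite{Si}.

As $X$ need not be semipositive, we pass to a double cover. Write $K_X=f^*K'$.
Take an ample line bundle $\mathcal L$ on $Y$ and $e\ge n$ such that
$e\mathcal L-K'$ is very ample. Let $Y'\to Y$ be the double cover defined by a
general section of $2(e\mathcal L-K')$. Then $X'=X\times_YY'$ is smooth and
$c_1(X')$ is divisible by $e$, so $X'$ is semipositive.

The moduli space of contracted genus zero stable maps to $X'$ is the base change
of that for $X$ along $Y'\to Y$. Its virtual class is the flat pullback, because
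the cotangent complex of $X'/X$ comes from $Y'$ and $H^1(C,\cO_C)=0$ for a curve
$C$ of genus zero. Applying the theorem to $X'$ and summing over the classes
above $\beta$, we get
\[
2A_\beta=\sum_{k\mid\beta}k^{-1}n_{\beta/k}
\]
with integral operators $n_{\beta'}$. This gives (i). If $p$ is odd and does not
divide $\beta$, it also gives $pA_{p\beta}\equiv A_\beta \bmod p$, whence (ii).
\end{proof}

\section{Symmetries of the period map}\label{sec:sym}
In \S\S\ref{sec:sym}--\ref{sec:proof} we assume that the quantum connection
converges.

\subsection{The period map}
Let $G$ be the identity component of the group of automorphisms of $H$ which
preserve $\langle~,~\rangle$ and commute with $I_0$. It is defined over $\Q$.
Its Lie algebra is graded, $\fg=\bigoplus\fg^k$, and $\fg^1$ contains $H^1$ and
all $A_\beta$. Let $\check D$ be the $G$-orbit of the flag $F$. The stabilizer
of $F$ has Lie algebra $\fg^{\le0}$. The \emph{period map} is
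\[
\Phi:\cU\to\check D,\qquad\Phi(\tau)=L(\tau)F .
\]
It is an embedding, since $L(\tau)1\equiv1+\tau$ modulo $H^{\ge2}$.

Let $\fs\subset\fg$ be the Lie algebra of the elements whose vector field on
$\check D$ is tangent to $\Phi(\cU)$. Thus $\xi\in\fs$ if and only if, for all
$\tau$, the homogeneous components $y_k$ of $L(\tau)^{-1}\xi L(\tau)$ satisfy
\begin{equation}\label{sym}
y_k=0\quad(k\ge2),\qquad y_1=\Omega_\tau(y_11).
\end{equation}
Let $C$ be the Weil operator of the Hodge structure on $H$, and put
$\xi^*=C\bar\xi C^{-1}$.

\begin{lemma}\label{s1}
The Lie algebra $\fs$ is defined over $\Q$ and is stable under
$\xi\mapsto\xi^*$. Moreover $[H^1,\fs]\subset\fs$ and
$\fs\subset\fg^{\le0}+H^1$.
\end{lemma}
\begin{proof}
By \eqref{L}, the equations \eqref{sym} have the form
$\sum_\beta P_\beta(\xi,\tau)e^{\tau\cdot\beta}=0$, where $\beta=0$ is allowed.
The $P_\beta$ have rational coefficients, are linear in $\xi$, and are
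polynomials of bounded degree in $\tau$. So the equations are equivalent to
$P_\beta(\xi,\cdot)=0$ for all $\beta$, and $\fs$ is defined over $\Q$.

We have $P_\beta(e^{-a}\xi e^a,\tau)=P_\beta(\xi,\tau+a)$ for $a\in H^1$, which
gives $[H^1,\fs]\subset\fs$. The equation $P_0(\xi,0)=0$ says that
$\xi\in\fg^{\le0}+H^1$. Finally, $C$ is a ring automorphism of $H$ which
preserves $I_0$ and the degrees $\tau\cdot\beta$, and commutes with the
$A_\beta$. Hence it normalizes $\fs$.
\end{proof}

\subsection{The symmetries of nonnegative degree}
Put $\fq=\fs\cap\fg^{\ge0}$.
\begin{lemma}\label{s2}
We have $\fq=\fq_0\oplus I$, where
\[
\fq_0=\{\xi_0\in\fg^0\mid[\xi_0,H^1]\subset I,\ [\xi_0,A_\beta]=0
\text{ for all }\beta\}.
\]
In particular $\fq$ is algebraic and commutes with all $A_\beta$.
\end{lemma}
\begin{proof}
By Lemma \ref{s1}, an element of $\fq$ is $\xi_0+a$ with $\xi_0\in\fg^0$ and
$a\in H^1$. For this element
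\[
y_1=a+[\xi_0,\tau]+\sum e^{\tau\cdot\beta}[\xi_0,A_\beta],\qquad
y_11=a+b(\tau),
\]
where $b(\tau)=[\xi_0,\tau]1$. So \eqref{sym} gives $[\xi_0,\tau]=b(\tau)$ and
\[
[\xi_0,A_\beta]=\big((a+b(\tau))\cdot\beta\big)A_\beta .
\]
Suppose $A_\beta\ne0$. Then $b(\tau)\cdot\beta=0$, since $b$ is linear. By Lemma
\ref{integral} (ii), $p(a\cdot\beta)$ is an eigenvalue of $\ad\xi_0$ for
infinitely many $p$. Hence $a\cdot\beta=0$. This proves
$\fq\subset\fq_0\oplus I$.

Conversely, $e^aL(\tau)=L(\tau+a)$ for $a\in I$. For $g\in\exp\fq_0$ we have
$gL(\tau)g^{-1}=L(g\tau g^{-1})$ by the uniqueness of \eqref{L}, and $gF=F$. So
$\fq_0\oplus I\subset\fs$. An element $a\in I$ equals $\Omega_\tau(a)$. It
therefore commutes with all quantum multiplications, and so with the $A_\beta$.
\end{proof}

Fix an ample class $\omega$. The pairing identifies $\End(H)$ with
$H\otimes H\subset H^*(X\times X)$, and $\ad\omega$ with the cup product by
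$\omega\otimes1+1\otimes\omega$. On homogeneous elements of $\fg$, the
intersection form becomes the trace form up to sign. Therefore the hard
Lefschetz theorem and the Hodge--Riemann relations give, for $k\ge0$ and
$0\ne\xi\in\fg^{-k}$,
\begin{equation}\label{HR}
\begin{split}
&(\ad\omega)^{2k}\xi\ne0,\\
&\tr\big(\xi\,(\ad\omega)^{2k}\xi^*\big)\ne0\quad
\text{if }(\ad\omega)^{2k+1}\xi=0 .
\end{split}
\end{equation}

\begin{lemma}\label{s3}
If $\xi\in\fs$ satisfies $\tr(\xi a)=0$ for all $a\in I$, then $\xi\in\fq$.
\end{lemma}
\begin{proof}
Suppose that the lowest component $\xi_{-k}$ of $\xi$ has negative degree. The
element $(\ad\omega)^{2k}\xi$ of $\fs$ has a nonzero component of degree $k$.
Since $\fs\subset\fg^{\le1}$, we get $k=1$. For the same reason
$(\ad\omega)^3\xi_{-1}=0$. Now $a=(\ad\omega)^2\xi^*$ lies in
$\fs\cap\fg^{\ge1}=I$ and equals $(\ad\omega)^2\xi_{-1}^*$. By \eqref{HR},
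$\tr(\xi a)=\tr(\xi_{-1}a)\ne0$, a contradiction.
\end{proof}

\subsection{The symmetry group}
\begin{proposition}\label{group}
The Lie algebra $\fs$ is that of a connected algebraic subgroup
$\Sigma\subset G$ defined over $\Q$. Let $N$ be the identity component of the
normalizer of $\Sigma$, with Lie algebra $\fn$. Then $\Omega$ takes values in
$\fn\cap\fg^{>0}$, and $L(\tau)\in N$.
\end{proposition}
\begin{proof}
Take a maximal solvable subalgebra $\mathfrak b\subset\fs$ containing $I$. By
Lie's theorem $\tr(\xi a)=0$ for $\xi\in\mathfrak b$ and $a\in I$, as $a$ is
nilpotent. So $\mathfrak b\subset\fq$ by Lemma \ref{s3}.

It follows that $\fq$ contains the radical of $\fs$, so $\fs$ is the sum of
$\fq$ and a semisimple subalgebra. Both are algebraic, hence so is $\fs$. Next,
each $A_\beta$ is killed by $\ad\mathfrak b$. A vector of a finite dimensional
representation which is killed by a Borel subalgebra is invariant, so
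$[\fs,A_\beta]=0$. Together with Lemma \ref{s1}, this shows that $H^1$ and the
$A_\beta$ lie in $\fn\cap\fg^{>0}$. Thus $L$ takes values in the corresponding
unipotent group.
\end{proof}

\begin{proposition}\label{split}
Assume the spanning condition. Then $\fn=\fr\oplus\fn'$ for algebraic ideals
$\fr,\fn'$ defined over $\Q$ with the following properties: $\fr\subset\fs$
fixes $\Phi(\cU)$ pointwise, and $\fn'\cap\fs$ is the Lie algebra of the
unipotent radical of $\Sigma$.
\end{proposition}
\begin{proof}
The elements of $I=I_0$ are nilpotent and central in $\fg$. So $\fs=\fq$ by
Lemma \ref{s3}. Put $\fr=\{\xi_0\in\fq_0\mid[\xi_0,H^1]=0\}$. This algebraic
ideal of $\fs$ has degree zero and commutes with $L(\tau)$. Hence it fixes
$\Phi(\cU)$ pointwise.

The algebra $\fr$ is stable under $\xi\mapsto\xi^*$, so its trace form is
nondegenerate by \eqref{HR} with $k=0$. Hence the corresponding connected group
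$R$ is reductive. The algebra $\fq_0/\fr$ acts faithfully on $H^1$, mapping
$H^1$ to $I_0$ and $I_0$ to zero. So $\Sigma/R$ is unipotent. Thus $R$ is a
normal Levi subgroup of $\Sigma$. It is then the only Levi subgroup, and $N$
normalizes it.

Let $\fn'$ be the orthogonal complement of $\fr$ in $\fn$ for the trace form. It
is a complementary ideal and contains the Lie algebra of the unipotent radical
of $N$. It is algebraic because the trace form is rational on the cocharacters
of a maximal torus. The description of $\fn'\cap\fs$ follows by counting
dimensions.
\end{proof}

\section{The canonical connection}\label{sec:can}
In this section and the next we fix an algebraic model $(B,E,m)$, with $m$ a
local biholomorphism. Put $h=\dim H^1$.

\subsection{Jets of the period map}
Let $J_k$ be the variety of $k$-jets of $h$-dimensional submanifolds of
$\check D$, and let $j_k:\cU\to J_k$ be the jet of $\Phi(\cU)$. For
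$\xi\in\fg$, the vector $\xi\cdot j_k(\tau)$ is tangent to $j_k(\cU)$ exactly
when the normal component of $\xi$ along $\Phi(\cU)$ has zero $k$-jet at $\tau$.
These conditions define a decreasing sequence of subspaces $\fs_k(\tau)$ with
intersection $\fs$. Fix $k$ such that $\fs_k(\tau)=\fs$ outside a proper
analytic subset of $\cU$. There both maps
\[
G\times\cU\to J_i,\qquad(g,\tau)\mapsto g\,j_i(\tau)\qquad(i=k,k+1)
\]
have rank $\dim G+h-\dim\fs$. Let $Z_i$ be the Zariski closures of their images.
They are irreducible. We write $j=j_{k+1}$.

\begin{lemma}\label{dim}
We have $\dim Z_k=\dim Z_{k+1}=\dim G+h-\dim\fs$.
\end{lemma}
\begin{proof}
Consider the isomorphisms $E_y\to H$ which respect the pairing and $I_0$. After
replacing $B$ by a finite \'etale cover, a component of the variety of such
frames is a $G$-torsor $\cB_G\to B$ with a flat algebraic connection. After
shrinking $B'$, it has a flat trivialization $G\times B'$ in which the
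filtration is given by $(g,y)\mapsto g\Phi(m(y))$.

Over a Zariski open subset of $B$, the filtration thus defines a morphism
$\cB_G\to\check D$ which immerses the horizontal leaves. Taking jets of the
leaves gives equivariant morphisms $\psi_i:\cB_G\to J_i$. Over $B'$ we have
$\psi_i(g,y)=g\,j_i(m(y))$. So $Z_i$ is the closure of the image of $\psi_i$,
and its dimension is the generic rank of $\psi_i$.
\end{proof}

Put $\tilde\jmath(\tau)=L(\tau)^{-1}j(\tau)$. This is the jet at $\epsilon=0$ of
$\epsilon\mapsto L(\tau)^{-1}L(\tau+\epsilon)F$. In the chart
$\exp(\fg^{>0})F$, this submanifold is a graph over $\epsilon\in H^1$. Its
Taylor coefficients are polynomials over $\Q$ in the entries of $\Omega$ and of
its derivatives. By Lemma \ref{integral} (i), there is an integer $e>0$ such
that
\begin{equation}\label{jint}
\text{the coordinates of $\tilde\jmath$ lie in }\Z[1/e][[Q_1,\dots,Q_r]].
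\end{equation}
In particular $Z_{k+1}$ and $Z_k$ are defined over $\Q$.

\subsection{Construction of the connection}
\begin{proposition}\label{theta}
There are a smooth, geometrically irreducible, $N$-invariant locally closed
subvariety $P\subset Z_{k+1}$ and an algebraic one-form $\theta$ on $P$ with
values in $\fn/\fs$, both defined over $\Q$, with the following property. The
map $(g,\tau)\mapsto g\,j(\tau)$ is a submersion from a dense open subset of
$N\times\cU$ to $P$, and it pulls $\theta$ back to $dg\,g^{-1}\bmod\fs$. In
particular $d-\theta$ is flat.
\end{proposition}
\begin{proof}
A point of $J_{k+1}$ determines an $h$-plane in the tangent space of $J_k$ at
its image. For $g\,j(\tau)$ this is the tangent plane of $g\,j_k(\cU)$, which is
tangent to $Z_k$. By density, the plane is tangent to $Z_k$ for all points of
$Z_{k+1}$. By Lemma \ref{dim}, $Z_{k+1}\to Z_k$ is \'etale on a smooth dense
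$G$-invariant open subset $Z^\circ$. So the planes lift to an algebraic
distribution $\cC$ on $Z^\circ$, which has the $g\,j(\cU)$ as integral
manifolds.

For $\zeta\in Z^\circ$ put
$\fs_\zeta=\{\xi\in\fg\mid\xi\cdot\zeta\in\cC_\zeta\}$. At a general point
$g\,j(\tau)$ it equals $\Ad_g\fs$. After shrinking $Z^\circ$ over $\Q$, the map
$\zeta\mapsto\fs_\zeta$ is therefore an equivariant morphism to the $G$-orbit of
$\fs$ in a Grassmannian. Its fiber over $\fs$ is smooth of dimension
$\dim N+h-\dim\fs$. Let $P$ be the component of this fiber which contains the
connected set $j(\cU)\cap Z^\circ$.

The map $N\times\cU\dashrightarrow P$ has generic rank $\dim P$, so its image is
Zariski dense. It follows that $\cC$ is tangent to $P$. Since $L\in N$, it also
follows from \eqref{jint} that $P$ is defined over $\Q$. By counting dimensions,
$T_\zeta P=\cC_\zeta+\fn\cdot\zeta$ for every $\zeta\in P$. Define $\theta$ by
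$\theta(\cC_\zeta)=0$ and $\theta(\xi\cdot\zeta)=\xi\bmod\fs$. This is well
defined because $\fs_\zeta=\fs$.
\end{proof}

\subsection{The $p$-curvature}
\begin{theorem}\label{katz}
Let $\varrho$ be a representation of a connected finite cover of $N$, defined
over a number field, whose differential vanishes on $\fs$. Then the connection
$d-\varrho(\theta)$ on $P$ has nilpotent $p$-curvature at almost all primes. It
is regular and quasi-unipotent.
\end{theorem}
\begin{proof}
Let $\tilde N$ be the cover, and consider the map
$\nu(g,Q)=g\,\tilde\jmath(Q)=gL^{-1}j$ for $g\in\tilde N$. By Propositions
\ref{group} and \ref{theta}, it takes values generically in $P$, its
differential is generically surjective, and
\[
\nu^*\theta=dg\,g^{-1}-\Ad_g\Omega\mod\fs .
\]
So the gauge transformation $\varrho(g)$ identifies $\nu^*(d-\varrho(\theta))$
with
\begin{equation}\label{tri}
d+\sum_i\varrho(\Omega(\omega_i))\,d\log Q_i .
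\end{equation}
Here we used $I_0\subset\fs$. Since $\fn\cap\fg^{>0}$ is the Lie algebra of a
unipotent group, the matrices in \eqref{tri} are strictly triangular in a
suitable constant basis.

We spread out $\tilde N$, $\varrho$, $P$ and $\theta$ over a localized ring of
integers. By \eqref{jint} and Lemma \ref{integral} (i), the map $\nu$ and the
connection \eqref{tri} can be reduced modulo almost every prime. Let $\kappa$ be
the residue field, and let $\mathcal K$ be the function field of $\tilde N$ over
$\operatorname{Frac}\kappa[[Q]]$. That $\nu$ lands in $P$ and has surjective
differential is expressed by the nonvanishing of finitely many power series with
bounded denominators. So for almost all primes we get a point
$\nu\in P_\kappa(\mathcal K)$ for which
$\nu^*\Omega^1_{P_\kappa}\to\Omega^1_{\mathcal K/\kappa}$ is injective. We may
also assume that $P_\kappa$ is smooth and irreducible.

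This point lies over the generic point of $P_\kappa$. Otherwise the conormal
forms of the closure of its image would pull back to zero. The $p$-curvature of
\eqref{tri} is strictly triangular. The $p$-curvature commutes with pullback and
$d\nu$ is surjective. Hence the $p$-curvature operators of $d-\varrho(\theta)$
become simultaneously strictly triangular over $\mathcal K$, and they are
nilpotent.

Now pull the connection back to a smooth complex curve, and spread out over a
finitely generated ring. The $p$-curvature remains nilpotent. Katz's theorem
\cite[Theorem 13.0]{Ka} states that such a connection on a curve has regular
singular points and quasi-unipotent local monodromy.
\end{proof}

\section{Proof of Theorem \ref{general}}\label{sec:proof}
\subsection{Reduction of the structure group}
We shrink $B$ so that $\psi=\psi_{k+1}$ maps $\cB_G$ to $Z^\circ$. The frames
$\varphi$ with $\fs_{\psi(\varphi)}=\fs$ form a torsor under the normalizer of
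$\Sigma$. It is preserved by the connection, as one sees over $B'$. After a
further finite \'etale cover of $B$, we obtain an $N$-torsor $\cB\to B$ with a
flat algebraic connection and an equivariant morphism $\psi:\cB\to P$. Over a
small open set $B'$ we have a flat trivialization with
\begin{equation}\label{triv}
\cB|_{B'}=N\times B',\qquad\psi(g,y)=g\,j(m(y)).
\end{equation}
Let $\vartheta$ be the connection form, an algebraic $\fn$-valued one-form on
$\cB$. In \eqref{triv} it is $dg\,g^{-1}$. Hence
$\vartheta\equiv\psi^*\theta\bmod\fs$.

\subsection{The regular model}
The flat $N/\Sigma$-torsor $\cB/\Sigma\to B$ becomes trivial on $\cB$, with
connection $d-\psi^*\theta$. By Theorem \ref{katz}, applied to a faithful
representation of $N/\Sigma$, it is regular. Here we use that regularity can be
checked after a smooth surjective base change.

By Deligne's theorem \cite[II.5.9]{De70}, taking monodromy is a tensor
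equivalence between regular algebraic connections on $B$ and local systems. So
there is an algebraic $N$-torsor $\cB^{\rm reg}\to B$ with a regular flat
connection which is analytically isomorphic to $\cB$. The induced isomorphism
$\cB^{\rm reg}/\Sigma\cong\cB/\Sigma$ is algebraic, because both sides are
regular. Put
\[
B_1=\cB^{\rm reg}\times_{\cB/\Sigma}\cB .
\]
Consider the trivial bundle with fiber $H$ on $B_1$, with its constant pairing
and operators $\delta\in I_0$. We give it the connection
$d-\vartheta^{\rm reg}$ from the first factor, and the filtration defined by
$\cB\to P\to\check D$ from the second factor. The connection is the pullback of
the one associated with $\cB^{\rm reg}$, so it is regular.

By \eqref{triv}, a point of $B_1$ over $B'$ is a triple $(g',g,y)$ with
$s=g'^{-1}g\in\Sigma$. In the flat frame given by $g'$, the filtration is
$s\,\Phi(m(y))$. Since $\fs$ is tangent to $\Phi(\cU)$, for $s$ near $1$ and
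locally in $y$ this equals $\Phi(m_1(s,y))$ for a holomorphic map $m_1$. We have
$m_1(1,y)=m(y)$, so $m_1$ is a submersion. Thus we have constructed a regular
algebraic model, which proves (i).

\subsection{The quasi-unipotent model}
Assume the spanning condition. Let $\vartheta'$ be the $\fn'$-component of
$\vartheta$ in the decomposition of Proposition \ref{split}. On the trivial
bundle with fiber $H$ over $\cB$, take the connection $d-\vartheta'$ and the
filtration defined by $\psi$. The connection is flat because $\fn\to\fn'$ is a
homomorphism.

In \eqref{triv}, write an element $g$ near $1$ as $g'g''$ with $g'\in\exp\fn'$
and $g''\in\exp\fr$. Then $\vartheta'=dg'\,g'^{-1}$. In the flat frame given by
$g'$, the filtration is $g''\Phi(m(y))=\Phi(m(y))$. So this is an algebraic
model.

Let $N'$ be the connected group with Lie algebra $\fn'$, so that $N'\times R$ is
a finite cover of $N$. Take a composition series of the $N'$-module $H$ over
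$\bar\Q$, and let $R$ act trivially on its factors. The nilpotent ideal
$\fn'\cap\fs$ acts trivially on them, so each factor is a representation
$\varrho$ as in Theorem \ref{katz}. Hence $d-\vartheta'$ is a successive
extension of connections $\psi^*(d-\varrho(\theta))$. Regularity,
quasi-unipotence and nilpotence of the $p$-curvature are preserved by pullbacks
and extensions. This proves (ii).\qed

\section{Shift operators on a conic bundle}\label{sec:shift}
From now on $f$ is crepant and birational, and convergence is not assumed.

\subsection{The variety $W$}
Since $\ell$ is big, we may subtract multiples of $\ell$ from the $\omega_i$ and
assume that $\omega_i^{-1}$ has a nonzero section $s_i$. Let $u_1,\dots,u_r$ be
the coordinates of $\mathbb A^r$, on which $T=(\C^*)^r$ acts in the standard
way. Take the closure of the graph of the rational map from
$X\times\mathbb A^r$ to the fiber product of the bundles
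$\PP(\cO\oplus\omega_i^{-1})$ given by $[w_i:v_i]=[u_i:s_i]$. Let $W$ be a
$T$-equivariant projective resolution of it which is an isomorphism over the
smooth locus, and let $\pi:W\to X$ be the projection. We omit $\pi^*$ from the
notation.

The variety $W$ is projective over $\mathbb A^r$. On it $u_i,v_i,w_i$ are
invariant sections of equivariant line bundles, $v_i$ and $w_i$ have no common
zero, and $u_iv_i=s_iw_i$. The equivariant classes
\[
\lambda_i=[u_i=0],\qquad a_i=[w_i=0],\qquad b_i=[v_i=0]+\omega_i
\]
therefore satisfy $a_i-b_i=\lambda_i$. The $\lambda_i$ are the equivariant
parameters. The open sets
\[
U=\{u_1\cdots u_r\ne0\},\qquad V=\{v_1w_1\cdots v_rw_r\ne0\}
\]
are $T$-torsors over $X$. They give restriction maps
$\rho_U,\rho_V:H_T^{\rm ev}(W)\to H$, which are the identity on $H$ and satisfy
\[
\rho_U(\lambda_i)=\rho_U(a_i)=0,\qquad\rho_V(\lambda_i)=-\omega_i .
\]

\subsection{Shift operators}
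For $k\in\Z^r$, let $E_k\to\PP^1$ be the bundle with fiber $W$ associated with
the $T$-torsor for which $u_i$ takes values in $\cO(k_i)$. We only count curves
in $W$ or $E_k$ whose image in $Y$ is a point. Choose an equivariant line bundle
$\eta$ on $W$ which is ample over $X\times\mathbb A^r$ and trivial on $U$.
Equivariant line bundles on $W$ induce line bundles on $E_k$. We give a fiber or
section class $\gamma$ the weight
\[
c^{\eta\cdot\gamma}\,q^{(a_1+\dots+a_r)\cdot\gamma}\prod_iQ_i^{\omega_i\cdot\gamma}.
\]
For fixed $k$ and $\pi_*\gamma$, only finitely many effective classes have
$\eta\cdot\gamma$ below a given bound. Hence the coefficients of the generating
series below lie in $\Q((c))$. We fix an embedding of abstract fields
$\Q((c))\subset\C$ and regard them as complex numbers.

Let $\sigma=\sum\sigma_k$, with $\sigma_k\in H^k$, be a formal bulk parameter.
Put $\cA=\C[[z,Q,q,\sigma]]$. Let $M$ be the $\lambda$-adic completion of
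$H_T^{\rm ev}(W)\otimes\cA$. It is a finite free $\cA[[\lambda]]$-module. For
$y=u_i,v_i,w_i$, let $M_y$ be the submodule generated by the classes supported
on $\{y=0\}$.

The cohomology of $W$ is pure, since $W$ is smooth and retracts to its
projective fiber over $0\in\mathbb A^r$. By \cite[8.2.8]{De74}, a pure class
which vanishes outside a union of divisors is a sum of classes supported on the
individual divisors. Applying this to approximations of the Borel construction,
we get
\begin{equation}\label{ker}
\operatorname{Ker}\rho_U=\sum_iM_{u_i},\qquad
\operatorname{Ker}\rho_V=\sum_i(M_{v_i}+M_{w_i}).
\end{equation}

The big equivariant quantum connection of $W$, in the directions $z,Q,\sigma$,
is
\begin{equation}\label{big}
\nabla^W=d+z^{-1}\Big(\sum_i\omega_i\,d\log Q_i+d\sigma\Big)*
+\big(\mu-z^{-1}\mathsf E*\big)\,d\log z .
\end{equation}
Here $\mu$ is half the cohomological degree and
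$\mathsf E=c_1^T(W)+\sum(1-k)\sigma_k$. We define $\nabla^X$ in the same way,
using the contracted curves of $X$. A connected curve which meets $U$ lies in
some $X\times\{u\}$. Hence $\rho_U$ is a homomorphism of quantum rings and
carries $\nabla^W$ to $\nabla^X$. By the dimension axiom, the product of $X$
satisfies
\begin{equation}\label{filt}
H^{\ge j}*H^{\ge k}\subset H^{\ge j+k}.
\end{equation}

The shift operator of $E_k$ is defined by the stable maps in section classes
with marked points over $0$ and $\infty$ and any number of insertions of
$\sigma$. One pulls back by $\mathrm{ev}_0$ and pushes forward by
$\mathrm{ev}_\infty$, with $z$ the equivariant parameter of the rotation of
$\PP^1$; see \cite[Definition 3.9]{Ir17}. Let $\bS_i$ and $\bT_i$ be the
operators for $k=-e_i$ and $k=e_i$. The second is a priori defined by
localization in $\lambda$ and $z$ \cite[Remark 3.10]{Ir17}. We use the standard
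identities
\begin{equation}\label{shift}
\begin{gathered}
\bS_i\bS_j=\bS_j\bS_i,\qquad\bT_i=\bS_i^{-1},\\
\lambda_j\bS_i=\bS_i(\lambda_j+\delta_{ij}z),\qquad[\nabla^W,\bS_i]=0 .
\end{gathered}
\end{equation}
They follow from the fact that the fundamental solution conjugates the shift
operators to explicit operators on the fixed loci \cite[Theorem 3.14,
Corollaries 3.15, 3.16]{Ir17}. The localization proof given there applies to
both signs of $k$; see also \cite[\S8]{MO}. No correction monomials occur,
because our weights are defined by equivariant line bundles. The directions $Q$
and $z$ follow from the divisor equation and homogeneity.

\subsection{Support properties}
Let $\varepsilon:H\to H^0=\C$ be the projection.
\begin{lemma}\label{supp}
The quantum product of $W$ involves no negative powers of $q$. Moreover
\begin{itemize}
\item[(i)] $\bS_iM\subset q^{-1}M_{u_i}$ and $\bS_iM_{v_i}\subset M$;
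\item[(ii)] $\bT_iM_{u_i}\subset M$, $M_{w_i}\subset M_{u_i}$ and
$\bT_iM_{w_i}\subset qM$;
\item[(iii)] $\varepsilon\rho_U(\bT_iM_{u_i})\equiv0\bmod q$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $C$ be an irreducible component of a curve that we count. If $w_j$ is not
identically zero on $C$, then $a_j\cdot C\ge0$, with equality only if $w_j$ has
no zero on $C$. The same holds for $v_j$ and $b_j$, since $\omega_j$ is
$f$-ample. One of the two cases always occurs. The difference
$(a_j-b_j)\cdot C$ is $0$ for a curve in a fiber and $k_j$ for a section. In
particular $a_j\cdot C=b_j\cdot C\ge0$ unless $C$ is a section and $k_j\ne0$.
This proves the first assertion.

(i) Let $k=-e_i$. Then $u_i$ vanishes on the curve and the other $u_j$ are
constant. So $\mathrm{ev}_\infty$ is proper with image in $\{u_i=0\}$. On the
section component, $b_i\cdot C=a_i\cdot C+1\ge0$. Hence the exponent of $q$ is
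at least $-1$. If it equals $-1$, then $b_i\cdot C=0$ on all components, and
$w_i$ vanishes on the section component. So $v_i$ has no zero on that component
and, by connectedness, none on the whole curve. Such curves do not contribute to
$\bS_iM_{v_i}$.

(ii) Let $k=e_i$. A section of $\cO(1)$ which vanishes at $0$ is determined by
its value at $\infty$. So $\mathrm{ev}_\infty$ is proper on
$\mathrm{ev}_0^{-1}\{u_i=0\}$, and $\bT_i$ is defined on $M_{u_i}$ without
localization. On the section component, $a_i\cdot C=b_i\cdot C+1\ge0$. If the
exponent of $q$ is zero, then as in (i) the curve does not meet $\{w_i=0\}$.
Finally, $w_i=0$ implies $u_i=0$.

(iii) Let $X^\circ\subset X$ be the complement of the exceptional locus and of
the zeros of the $s_j$. Then $\pi^{-1}(X^\circ)=X^\circ\times\mathbb A^r$. A
curve which meets this set is a section lying over a point of $X^\circ$, and its
exponent of $q$ is $1$. So modulo $q$, the image of $\bT_i$ restricts to zero on
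$\pi^{-1}(X^\circ)$.
\end{proof}

\section{Proof of Proposition \ref{exist}}\label{sec:model}
\subsection{The Fourier transform}
Let $x_1,\dots,x_r$ be new variables.
\begin{lemma}\label{fourier}
There is a unique $\cA$-linear map $\cF:M\to H\otimes\cA[[x]]$ such that
\begin{equation}\label{rel}
\cF(\alpha)=\alpha\quad(\alpha\in H),\qquad
\cF(m)=x_i\cF(\bT_im)\quad(m\in M_{u_i}).
\end{equation}
The target has a flat connection $\nabla$ in the directions $z,Q,\sigma,x$ such
that $\cF$ carries $\nabla^W$ to $\nabla$, and $\lambda_i$ to
$z\nabla_{x_i\partial_{x_i}}$. At $x=0$ it is $\nabla^X$.
\end{lemma}
\begin{proof}
By \eqref{ker}, any $m$ can be written as $\rho_U(m)+\sum m_i$ with
$m_i\in M_{u_i}$. Then \eqref{rel} gives the recursion
\begin{equation}\label{rec}
\cF(m)=\rho_U(m)+\sum_ix_i\cF(\bT_im_i),
\end{equation}
which proves uniqueness.

For existence, put $M'=M[q^{-1}]$ and $H'=H\otimes\cA[q^{-1}]$. By Lemma
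\ref{supp}, $\bS_i$ is injective on $M'$ with image $M_{u_i}[q^{-1}]$. Put
$M^{(j)}=\sum_{|k|=j}\bS^kM'$, where $k\in\Z_{\ge0}^r$. Then
$M'=H'\oplus M^{(1)}$. We claim that
\[
M^{(j)}/M^{(j+1)}=\bigoplus_{|k|=j}\bS^kH'.
\]
Only the directness needs proof. Suppose that
$\sum_{|l|=j}\bS^l\alpha_l\in M^{(j+1)}$ with $\alpha_l\in H'$. Fix $k$ with
$|k|=j$, and multiply by
\[
P_k=\prod_i\prod_{0\le s<k_i}(\lambda_i-sz).
\]
Since $(\lambda_i-sz)\bS_i^s=\bS_i^s\lambda_i$ and
$\lambda_iM'\subset\bS_iM'$, we have $P_k\bS^lM'\subset\bS^{\max(k,l)}M'$. This
lies in $\bS^kM^{(1)}$ if $|l|\ge j$ and $l\ne k$. On the other hand,
$P_k\bS^k\alpha_k\equiv k!\,z^j\bS^k\alpha_k$ modulo $\bS^kM^{(1)}$. As $\bS^k$
is injective, $\alpha_k=0$. This proves the claim.

So the completion of $M'$ with respect to the $M^{(j)}$ is $H'[[x]]$, where
$x_i$ acts as $\bS_i$. Let $\cF$ be the natural map to the completion. It
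satisfies \eqref{rel}, and by \eqref{rec} it involves no negative powers of $q$
on $M$. By \eqref{shift}, $\nabla^W$ and the $\lambda_i/z$ extend to the
completion and define $\nabla$. At $x=0$ we have $\cF=\rho_U$.
\end{proof}

\emph{From now on we put $q=0$.} Lemma \ref{supp} (iii) and \eqref{rec} then
give $\varepsilon\cF=\varepsilon\rho_U$. Write
$z\nabla_{x_i\partial_{x_i}}=zx_i\partial_{x_i}+\Lambda_i$, so that
$\Lambda_i\alpha=\cF(\lambda_i\alpha)$. By \eqref{rel}, $\Lambda_i$ is divisible
by $x_i$. The next lemma is the usual unfolding argument; compare \cite{HM}.

\begin{lemma}\label{unfold}
There are $\tau\in H[[Q,\sigma,x]]$ and $\Gamma\in\End(H)[[z,Q,\sigma,x]]$, with
$\tau=\sigma$ and $\Gamma=1$ at $x=0$, such that
\begin{equation}\label{iso}
\Gamma\circ\nabla=(\tau^*\nabla^X)\circ\Gamma .
\end{equation}
Moreover $\Gamma$ commutes with $I_0$, $\varepsilon\Gamma=\varepsilon$, and
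$\varepsilon\tau=\sigma_0$.
\end{lemma}
\begin{proof}
Let $\sigma^a$ be the coordinates for a homogeneous rational basis $\phi_a$ of
$H$ with $\phi_0=1$. Let $C_a$ be $z\nabla_{\partial/\partial\sigma^a}$ modulo
$z$. These operators commute and the $C_a1$ form a basis. So an operator
commuting with all $C_a$ is determined by its value on $1$, and is a combination
of the $C_a$.

Applying this to $\Lambda_i/x_i$ modulo $z$, we find unique vector fields
$\xi_i=\partial_{x_i}-\sum_av_i^a\,\partial/\partial\sigma^a$, independent of
$z$, such that $\nabla_{\xi_i}$ has no pole at $z=0$. The bracket
$[\xi_i,\xi_j]$ has the same property and only involves the
$\partial/\partial\sigma^a$. Hence it is zero. Define $\tau$ by $\xi_i\tau=0$,
and let $\Gamma^{-1}$ be the parallel transport along the $\xi_i$ from $x=0$. By
flatness, the connection in this frame and in the coordinates $(z,Q,\tau,x)$ is
pulled back from $x=0$. This is \eqref{iso}.

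By the divisor equation, a class in $I_0$ acts by the cup product in the quantum
ring of $W$ and commutes with the shift operators. So it commutes with $\cF$ and
the $\nabla_{\xi_i}$, and hence with $\Gamma$. By \eqref{filt},
$\varepsilon\cF=\varepsilon\rho_U$ is a ring homomorphism. Therefore
$\varepsilon$ carries $\nabla$ to $d+d\sigma_0/z$ in the directions $\sigma,x$.
This gives $\xi_i\sigma_0=0$ and the last two identities.
\end{proof}

\subsection{Rationality}
Put $t_i=1/x_i$ and $\K=\operatorname{Frac}\C[[Q]]$.
\begin{lemma}\label{rational}
Let $m\in M$.\\
(i) The coefficients of $\cF(m)$ as a series in $z,\sigma$ lie in
$H\otimes\K(x)$.\\
(ii) Its coefficients as a series in $z,Q,\sigma$ lie in $H\otimes\C(x)$ and are
regular at $t=0$. At $t=0$ we have $\cF(m)=\rho_V(m)$.
\end{lemma}
\begin{proof}
(i) Modulo $z$, the matrix $\Lambda_i$ is conjugate to the quantum
multiplication by $x_i\partial_{x_i}\tau\in H^{>0}$. It is nilpotent by
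\eqref{filt}. Let $\fm=(z,\sigma)$ and fix $k$. Since
$\cF(\lambda_im)=(zx_i\partial_{x_i}+\Lambda_i)\cF(m)$, the map
$\cF\bmod\fm^k$ kills $\lambda_i^KM$ for $K=k\dim H$. So it factors through
\[
M/(q,\fm^k,\lambda_1^K,\dots,\lambda_r^K)M,
\]
which is a finite free $\C[[Q]]$-module.

The equations \eqref{rel}, together with $\cA$-linearity, are now linear
equations with coefficients in $\K[x]$ for finitely many unknowns. Take a
solution of the associated homogeneous system over $\K(x)$ and clear its
denominators. By \eqref{rec}, its entries lie in every power of the ideal $(x)$,
so it is zero. Hence the system has at most one solution over any extension of
$\K(x)$. It has the solution $\cF\bmod\fm^k$, which is therefore defined over
$\K(x)$.

(ii) The same argument with $\fm=(z,Q,\sigma)$ gives rationality over $\C$. The
image of $\cF\bmod\fm^k$ generates a finite module $\mathcal M$ over the local
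ring $\C[t]_{(t)}$. By Lemma \ref{supp},
\[
\cF(m)=t_i\cF(\bS_im)\quad(m\in M_{v_i}),\qquad\cF(m)=0\quad(m\in M_{w_i}).
\]
So \eqref{ker} gives $\cF(m)\in\rho_V(m)+(t)\mathcal M$ for all $m$. By
Nakayama's lemma, $\mathcal M$ is generated by the constant vectors. Both
assertions follow.
\end{proof}

The matrices of $z\nabla$ consist of values of $\cF$, so Lemma \ref{rational}
applies to them.

\subsection{Continuation to $t=0$}
\begin{lemma}\label{cont}
The coefficients of $\tau$ and $\Gamma$, as series in $z,Q,\sigma$, continue
analytically along a path from $x=0$ to $t=0$. There
\[
\tau=\sum_i\omega_i\log t_i+\tau',
\]
where the coefficients of $\tau'$, $\Gamma$ and $\Gamma^{-1}$ are holomorphic at
$t=0$. The identity \eqref{iso} and the last three properties in Lemma
\ref{unfold} continue to hold.
\end{lemma}
\begin{proof}
We use a Birkhoff factorization, as in \cite{CG}. Let $\mathbf L(\tau)$ be the
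standard fundamental solution of $\nabla^X$ \cite[Proposition 2.2]{Ir17}. It
carries $\nabla^X$ to $d+z^{-1}\sum\omega_j\,d\log Q_j$ in the directions
$Q,\tau$, and it satisfies
\[
\mathbf L=1+O(z^{-1}),\qquad\mathbf L1=1+\tau/z+O(z^{-2}),\qquad
\mathbf L|_{Q=0}=e^{\tau/z}.
\]

Modulo $Q$, all curves lie in fibers of $\pi$. So the shift operators and the
quantum product are $H$-linear, and hence so is $\cF$. Thus, modulo
$(Q,\sigma)$, the matrix of $z\nabla_{Q_j\partial_{Q_j}}$ is $\omega_j$, and
$\Lambda_i$ is the cup product by a class
$\Lambda_i^0\in H^{>0}\otimes\C(x)[[z]]$. The form
$\sum\Lambda_i^0\,d\log x_i$ is closed by flatness. Let
$\varphi=\varphi_0+z\varphi_+$ be its primitive which vanishes at $x=0$, with
$\varphi_0$ independent of $z$. By \eqref{iso},
\[
\mathbf L(\tau)\Gamma=e^{\varphi/z}\,\Xi,\qquad\Xi\equiv1\bmod(Q,\sigma).
\]
The differential equations in $Q$ and $\sigma$ determine $\Xi$ recursively from
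the matrices of $\nabla$. Only the operators $kz$ and $kz+\ad\omega_j$, with
$k>0$, have to be inverted. By Lemma \ref{rational} (ii), the coefficients of
$\Xi$ as a series in $Q,\sigma$ lie in $\End(H)\otimes\C[t]_{(t)}((z))$.

Factor $e^{\varphi_+}\Xi e^{-\varphi_+}=\Xi_-\Xi_+$ order by order in
$(Q,\sigma)$, with $\Xi_-=1+O(z^{-1})$ and $\Xi_+$ regular at $z=0$. By the
uniqueness of such factorizations,
\[
\mathbf L(\tau)=e^{\varphi_0/z}\Xi_-,\qquad\Gamma=\Xi_+e^{\varphi_+}.
\]
As $\varphi$ is nilpotent, every coefficient of $\tau-\varphi_0$ and of
$\Gamma^{\pm1}$ is a polynomial in coefficients of $\varphi_+$ and $\Xi$.

Choose a ray from $0$ to $\infty$ in $(\C^*)^r$ which avoids the poles of the
countably many rational functions involved. All coefficients continue along it.
Each coefficient of \eqref{iso} is a polynomial relation among finitely many of
these functions, their derivatives, and the exponentials of the degrees of the
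$H^1$-component of $\varphi_0$. So it persists, as do the other properties.

At $t=0$ we have $\Lambda_i^0=\rho_V(\lambda_i)=-\omega_i$. Since the residues
of a closed logarithmic form are constant, the coefficients of
$\varphi-\sum\omega_i\log t_i$ are holomorphic at $t=0$. The lemma follows.
\end{proof}

\subsection{Passing to the small quantum connection}
We put $\sigma=0$ and regard the $Q_i$ as constants in $\K$. Let
$\cO=\K[t]_{(t)}$ and $\hat\cO=\K[[t]]$. By Lemma \ref{rational}, the matrices of
$z\nabla_{t_i\partial_{t_i}}$, $z\nabla_{z\partial_z}$ and $C_a$ have entries in
$\cO[[z]]$, because $\hat\cO\cap\K(t)=\cO$. By Lemma \ref{cont} and the divisor
equation, $\Gamma$ identifies $\nabla$ with $\nabla^X$ at the Novikov variables
$Q_it_i$ and the bulk parameter $\tau'=\sum_{k\ge1}\tau'_k$, where
$\tau'_k\in H^k\otimes\hat\cO$.

We remove the $\tau'_k$ with $k\ge2$ by taking an associated graded module, as
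one does for a Brieskorn lattice \cite{SS}. Give $z^jH^k$ the weight $j+k$.

\begin{lemma}\label{small}
There is a weight-preserving $\Pi\in\End(H)\otimes\hat\cO[z]$, with
$\Pi|_{t=0}=1$ and $\Pi1=1$, having the following property. Consider the quantum
cohomology of $X$ at the Novikov variables $Q_it_i$ and the parameter $\tau'_1$.
In the frame $\Pi\phi_a$, the following have matrices over $\cO[z]$: the
operators $z\nabla^X_{t_i\partial_{t_i}}$, the operators $\delta\in I_0$, and
the pairing $\int_X\alpha(-z)\cup\alpha'(z)$.
\end{lemma}
\begin{proof}
Put $\Theta=\nabla_{z\partial_z}+c_1(X)/z$. Since $c_1(X)\in I_0$,
\[
\Gamma\Theta\Gamma^{-1}=z\partial_z+\mu+z^{-1}\sum_{k\ge2}(k-1)\tau'_k* .
\]
The last term strictly raises the weight, by \eqref{filt}. It follows that, for
$v\in H\otimes\hat\cO[[z]]$, the element $\Gamma v$ has weight $\ge w$ if and
only if
\[
(\Theta-w)(\Theta-w-1)\cdots(\Theta-w-n+1)\,v\in z^wH\otimes\hat\cO[[z]].
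\]
This condition only depends on $v\bmod z^w$, and it is a finite linear system
over $\cO$. Its solutions over $\hat\cO$ are spanned by its solutions over
$\cO$, by flatness. So we can find $v_a\in H\otimes\cO[[z]]$ such that
$\Gamma v_a$ has weight $\ge\deg\phi_a$ and is congruent to $\phi_a$ modulo
$(t)$ and terms of higher weight. We may take $v_0=1$, as
$\varepsilon\Gamma=\varepsilon$. Let $\Pi\phi_a$ be the part of $\Gamma v_a$ of
weight $\deg\phi_a$.

The $v_a$ form a basis over $\cO[[z]]$. In this basis,
$z\nabla_{t_i\partial_{t_i}}$ and $\delta$ have matrices over $\cO[[z]]$ and
raise the weight by at least one. Every insertion of a class $\tau'_k$ with
$k\ge2$ raises the weight further. So the parts of weight exactly one are the
matrices in the statement.

Next, the $\cO$-span of the operators $C_b$ contains a unique element which
sends $v_0$ to $v_a$ modulo $z$. Its leading part is the small quantum
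multiplication by $\Pi\phi_a|_{z=0}$. Hence the small quantum product has
structure constants in $\cO$ in the frame $\Pi\phi_a|_{z=0}$.

Let $\Psi=\sum z^k\Psi_k$ be the matrix of the pairing. The class
$\ell^n=\ell^n\cdot1$ has coordinates in $\cO$, and its integral is a nonzero
constant. Together with the previous paragraph, this shows that $\Psi_0$ has
entries in $\cO$. Put $D=\sum t_i\partial_{t_i}$. Choose $e$ such that
$\omega=\sum\omega_i+e\ell$ is ample, and let $A=\sum z^kA_k$ be the matrix of
$z\nabla^X_D+e\ell$. Flatness of the pairing says that
\[
zD\Psi=\Psi A(z)-A(-z)^{\mathsf T}\Psi .
\]
Write $\Psi_k=\Psi_0R_k$, so that $R_k$ has degree $-k$. The coefficient of
$z^k$ expresses $[R_k,A_0]$ in terms of $A$ and of
$\Psi_0,\dots,\Psi_{k-1}$ and their derivatives. At $t=0$ we have $A_0=\omega$,
and $\ad\omega$ is injective in negative degrees by the hard Lefschetz theorem.
By induction, all $\Psi_k$ have entries in $\cO$.
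\end{proof}

\subsection{Completion of the proof}
Choose an embedding of abstract fields $\K\subset\C$ and apply it to all
coefficients in Lemma \ref{small}. The invariants of $X$ are rational, so they
do not change. The constants $Q^\beta e^{\tau'_1(0)\cdot\beta}$ become the values
of a complex character of the lattice of curve classes. We therefore obtain
$g\in H^1[[t]]$ such that the quantum connection, pulled back by
\[
t\mapsto\sum_i\omega_i\log t_i+g(t),
\]
has the form $d+\sum A_i(t)\,d\log t_i$ in the frame $\Pi|_{z=1}$. The $A_i$ are
rational and regular at $t=0$. The same is true of the matrices of the pairing
and of $I_0$, and $\Pi|_{z=1}$ preserves $F$.

The formal power series
$\Xi=e^{-\sum\omega_i\log t_i}L\,\Pi|_{z=1}$ satisfies
\[
t_i\partial_{t_i}\Xi+\omega_i\Xi=\Xi A_i .
\]
This system has logarithmic poles and holomorphic coefficients, so $\Xi$
converges. The factor $e^{-\sum\omega_i\log t_i}L$ is unipotent and block lower
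triangular for the grading of $H$, while $\Pi|_{z=1}$ is block upper triangular.
The factors of such a decomposition are rational functions of the product. Hence
both converge, and so does $g$, which is the $H^1$-component of the first factor
applied to $1$.

Write $g\equiv\sum g_i\omega_i\bmod I_0$. Then $Q_i=t_ie^{g_i(t)}$ is a
biholomorphism near $0$, and it follows that the quantum connection converges.

Finally, let $B_0\subset(\C^*)^r$ be the open set on which all the matrices are
regular and the pairing is nondegenerate. On $B=B_0\times I_0$ take the
connection $d+\sum A_i\,d\log t_i+d\delta$, where $\delta\in I_0$ acts by its
matrix in the above frame. With the mirror map
$m(t,\delta)=\sum\omega_i\log t_i+g(t)+\delta$, this is an algebraic model.
This proves Proposition \ref{exist}, and with it Theorem \ref{main}.\qed

\end{document}
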